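\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathbb K}
\newcommand{\e}{\varepsilon}
\newcommand{\bmo}[1]{\|#1\|_{BMO}}
\newcommand{\hyp}[1]{\textbf{(#1)}}

\title{\textsc{Multidimensional quadratic BSDEs beyond small BMO estimates}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harter and Richou solve a system of quadratic backward stochastic differential equations (BSDEs) when its truncations satisfy a small uniform BMO estimate. We remove the smallness for generators with the Bensoussan--Frehse structure. Under the usual a priori boundedness condition, such systems then have a solution for every bounded terminal condition, with no Markov assumption. For locally Lipschitz generators and data with bounded Malliavin derivatives, the solution is unique and $Z$ is bounded. For generators without structure we obtain explicit thresholds that are optimal for uniqueness, and we show that smallness cannot simply be dropped. The method also gives strong solutions of multidimensional BSDEs with a continuous generator of linear growth.
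\end{abstract}

\section{Introduction}

\paragraph{Backward stochastic differential equations}
This paper concerns the equation
\begin{equation}\label{bsde}
Y_t=\xi+\int_t^T f(s,Y_s,Z_s)\,ds-\int_t^T Z_s\,dW_s,\qquad 0\le t\le T,
\end{equation}
where $Y$ takes values in $\R^d$ and $Z$ in $\R^{d\times k}$. It is well posed for Lipschitz $f$ \cite{PP}. When $d=1$, comparison arguments give solutions for continuous generators of linear growth \cite{LSM} and, for bounded $\xi$, of quadratic growth \cite{Kob}. When $d>1$, a quadratic system with bounded data may have no solution \cite{FdR}, although small data are allowed \cite{Tev}.

Harter and Richou \cite{HR}, extending the scalar method of \cite{BE}, reduce the problem to an a priori estimate. If the solutions of the truncated equations have BMO norm below a constant $\B^m(L_y,L_z)$, which is less than $0.18/L_z$, they obtain existence and uniqueness. They also obtain a bound on $Z$ when the data have bounded Malliavin derivatives. They observe that the smallness could be removed, at least for $L_y=0$, if matrix-valued stochastic exponentials satisfied a reverse H\"older inequality. Jackson and \v Zitkovi\'c \cite{JZ1} showed that this inequality fails in general.

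For large data the main structural condition is that of Bensoussan and Frehse \cite{BF}. Xing and \v Zitkovi\'c \cite{XZ} combined it with an a priori boundedness condition and solved the Markovian problem with H\"older terminal data. Outside the Markovian setting, global results are known for special classes: diagonal \cite{HT}, triangular \cite{JZ1}, and the classes of \cite{Jac,FHT}. The closest result is due to Wang \cite{Wang}. For $d=2$, $k=1$ and $f^i(z)=z^i(z^1+z^2)-\frac{\alpha_i}2(z^i)^2$, Wang proves existence for every bounded $\xi$ and shows that uniqueness can fail. To our knowledge the general non-Markovian problem has remained open. The same is true for merely continuous generators of linear growth. There, strong solutions are known for Markovian data \cite{HLP} and for bounded generators whose data depend on finitely many values of a diffusion \cite{HM}; for weak solutions see \cite{BR}.

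\paragraph{Our approach}
We keep the scheme of \cite{HR}, but we do not linearize the equation over the whole time interval. Instead we use a Liouville property: a process with quadratic drift and bounded BMO norm which is nearly constant at the final time is nearly constant throughout. This holds under the Bensoussan--Frehse structure whatever the BMO bound. Without structure it holds up to an explicit bound.

For regular data, a pigeonhole argument over time scales turns this property into a small BMO norm on short intervals. This replaces the hole-filling technique of \cite{BF,XZ}. For general data there is no compactness. We let the truncation level depend on $(t,\omega)$, and we show by Baire's theorem that the levels can be chosen so that the approximations converge strongly.

Several ingredients have precedents. Sets of limit values and measurable selections are used for stochastic games in \cite{MP} and for BSDEs in \cite{Wang}. Existence by Baire category is a classical method for differential inclusions \cite{DP}. That solutions are closed under uniform convergence in probability is proved in \cite{JZ2}. Our constants come from Bellman functions, as in \cite{SV}. Our examples are related to Kendall's propeller \cite{Ken}, to the counterexample in \cite{JZ1}, and to the generator of \cite{FdR}.

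\paragraph{Structure of the paper}
Section \ref{main} states the results. Section \ref{tools} proves a linear estimate, the Liouville property and the selection principle. Section \ref{general} proves the general theorems and constructs the counterexamples. Section \ref{appl} treats the applications.

\subsection{Notations}

$W$ is the canonical $k$-dimensional Brownian motion and $(\F_t)$ is its augmented filtration. Thus all martingales are continuous and all stopping times are predictable. We write $\E_\tau$ and $\PP_\tau$ for conditioning on $\F_\tau$. Norms of vectors and matrices are Euclidean, $z^i$ is the $i$th row of $z$, and $z^\top$ is its transpose. The spaces $\mathcal S^2$, $\mathcal S^\infty$, $\mathcal H^2$ are the usual ones. The letter $C$ denotes constants that may change from line to line.

\smallskip\noindent$\diamond$ \emph{BMO processes.} We set $\bmo Z^2=\sup_\tau\|\E_\tau\int_\tau^T|Z_s|^2ds\|_\infty$. By continuity, deterministic times suffice in the supremum. The norm on $[u,v]$ is that of $Z\mathbf 1_{[u,v]}$. We use two facts from \cite{Kaz}. First, $\E_\tau(\int_\tau^T|Z|^2)^n\le n!\,\bmo Z^{2n}$. Second, if $\bmo\ell\le B$, then $\mathcal E=\mathcal E(\int\ell\,dW)$ is a uniformly integrable martingale and $\E_\tau(\mathcal E_T/\mathcal E_\tau)^p\le C$, for some $p>1$ and $C$ depending only on $B$.

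\smallskip\noindent$\diamond$ \emph{Gronwall's inequality.} Let $dU=-F\,ds+V\,dW$ on $[t,v]$, with $U,V$ square integrable given $\F_t$ and $|F|\le c|U|+g$. Gronwall's lemma for $s\mapsto\E_t|U_s|$ gives
\begin{equation}\label{gron}
|U_t|\le e^{cT}\,\E_t\Big[|U_v|+\int_t^v g\,ds\Big].
\end{equation}

\smallskip\noindent$\diamond$ \emph{Shifts.} For $h\in L^2([0,T],\R^k)$, let $\theta_h$ denote composition with $\omega\mapsto\omega+\int_0^\cdot h$. A variable $\eta\in L^2$ is \emph{$\Lambda$-Lipschitz} if $|\theta_h\eta-\eta|\le\Lambda\|h\|_{L^1}$ a.s.\ for every $h$. Its conditional expectations $\E_t\eta$ are then $\Lambda$-Lipschitz too. If $\eta\in\mathbb D^{1,2}$ has Malliavin derivative bounded by $\Lambda$, then $\eta$ is $\Lambda$-Lipschitz, because $\theta_h\eta-\eta=\int_0^1\theta_{sh}\langle D\eta,h\rangle\,ds$. The following converse is proved in the appendix.

\begin{lem}\label{lip}
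Let $dY=-F\,dt+Z\,dW$ with $F,Z\in L^2(dt\otimes d\PP)$. If every $Y_t$ is $\Lambda$-Lipschitz, then $|Z|\le\sqrt k\,\Lambda$ a.e.
\end{lem}

\subsection{Framework and first assumptions}

Generators are random and progressively measurable. A solution is a pair $(Y,Z)\in\mathcal S^2\times\mathcal H^2$ that satisfies \eqref{bsde}, with $\int_0^T|f(s,Y_s,Z_s)|ds<\infty$ a.s. The basic assumption is the one of \cite{HR}; we may take $L_z>0$.

\begin{itemize}
\item[\hyp H] $\E[|\xi|^2+\int_0^T|f(s,0,0)|^2ds]<\infty$, and
\begin{align*}
|f(t,y,z)-f(t,y',z)|&\le(K_y+L_y|z|^2)|y-y'|,\\
|f(t,y,z)-f(t,y,z')|&\le\big(K_z+L_z(|z|+|z'|)\big)|z-z'|.
\end{align*}
\end{itemize}
In particular $f(t,\cdot,0)$ is $K_y$-Lipschitz and
\begin{equation}\label{growth}
|f(t,y,z)-f(t,y,0)|\le K_z|z|+L_z|z|^2 .
\end{equation}
The Bensoussan--Frehse structure is used in the following form.
\begin{itemize}
\item[\hyp{BF}] There are $C$ and a nondecreasing $\kappa$, with $\kappa(r)/r^2\to0$ at infinity, such that for all $i$
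\[|f^i(t,y,z)-f^i(t,y,0)|\le C|z|\sum_{j\le i}|z^j|+\kappa(|z|).\]
\end{itemize}
This allows terms $z^i\cdot\ell^i(t,y,z)$ with $|\ell^i|\le C(1+|z|)$, triangular quadratic terms, and subquadratic terms.

Let $\rho^M$ be the projection on the centred ball of radius $M$; a smooth radial truncation would serve equally well. Put $f^M(t,y,z)=f(t,y,\rho^Mz)$, and let $(Y^M,Z^M)$ solve the Lipschitz equation with data $(\xi,f^M)$.

A \emph{level} is a process $N=\sum_iN_i\mathbf 1_{(t_i,t_{i+1}]}$, where $(t_i)$ is a finite partition of $[0,T]$ and each $N_i$ is a bounded $\F_{t_i}$-measurable positive integer. We write $(Y^N,Z^N)$ for the solution with the Lipschitz generator $f^{N_t}(t,y,z)$.

Finally we define two constants:
\begin{equation}\label{constants}
\B_1^2=\int_0^{1/(L_y+2L_z^2)}\frac{1-L_yw}{1+(2L_z^2-L_y)w}\,dw,\qquad
\B_2^2=\frac1{2L_z^2}\min_{s>1}\Big(s+\frac{1-e^{-s}}{s-1}\Big).
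\end{equation}
The minimum is attained at the root $s_*\approx1.8414$ of $s=2-e^{-s}$ and equals $1+s_*$. Hence $\B_2\approx1.192/L_z$, whatever $L_y$ is. The constant $\B_1$ is largest for $L_y=0$, where it equals $\sqrt{(\ln2)/2}/L_z\approx0.589/L_z$.

\section{Main results}\label{main}

\subsection{General existence and uniqueness results}

\subsubsection{Data with bounded Malliavin derivatives}

\begin{itemize}
\item[\hyp D] $\xi$ and all $f(t,y,z)$ lie in $\mathbb D^{1,2}$, with $|D_u\xi|\le C$ and $|D_uf(t,y,z)|\le C(1+|z|^2)$.
\item[\hyp{BMO}] There is $\K<\infty$ such that $\bmo{Z^M}\le\K$ for all large integers $M$.
\end{itemize}

\begin{theo}\label{th1}
Assume \hyp H, \hyp D and \hyp{BMO}. Assume also that either \hyp{BF} holds or $\K<\B_2$. Then \eqref{bsde} has a solution with $Z$ bounded. Every solution $(Y',Z')$ with $\bmo{Z'}<\B_2$ coincides with it. Under \hyp{BF}, so does every solution with $\bmo{Z'}<\infty$.
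\end{theo}

\begin{rema}
This contains \cite[Theorem 2.1]{HR}. The threshold $\B^m$ of that theorem solves $2mL_yx^2+2\sqrt2\,C'_mL_zx=1$, with $m>1$ and $C'_m>2$. The integrand in \eqref{constants} is at least $1/2$, so $\B_1^2\ge1/(2L_y+4L_z^2)$. It follows that $\B^m<\B_1<\B_2$.
\end{rema}

\subsubsection{General terminal values and generators}

\begin{itemize}
\item[\hyp{BMO$^*$}] There are $\K<\infty$ and $n_0$ such that $\bmo{Z^N}\le\K$ for all levels $N\ge n_0$.
\end{itemize}
This replaces assumption (BMO2,m) of \cite{HR}, which asks for uniformity over perturbed data instead. An estimate derived from pointwise bounds on the truncated generators holds for all levels as soon as it holds for constant ones.

\begin{theo}\label{th2}
Assume \hyp H.
\begin{enumerate}
\item[(i)] If \hyp{BMO$^*$} holds, and either \hyp{BF} holds or $\K<\B_2$, then \eqref{bsde} has a solution with $\bmo Z\le\K$.
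\item[(ii)] There is at most one solution with $\bmo Z<\B_1$.
\end{enumerate}
\end{theo}

\subsubsection{Optimality}

\begin{theo}\label{th3}
The following examples exist with $k=1$.
\begin{enumerate}
\item[(i)] Let $L_z>0$ and $K>\B_2$. There are data with $d=2$ that satisfy \hyp D and \hyp H (for some $L_y$), such that $Z^M=0$ for all $M$ and two solutions satisfy $\bmo Z\le K$.
\item[(ii)] Let $L_y\ge0$, $L_z>0$ and $K>\B_1$. There are data with $d=4$ that satisfy \hyp H, \hyp{BF} and \hyp{BMO$^*$} with $\K=K$, such that two solutions satisfy $\bmo Z\le K$.
\item[(iii)] There are a bounded $\xi$ and a deterministic $f(t,z)$, with $d=4$, that satisfy \hyp D, \hyp{BMO} and \hyp H with $K_y=L_y=K_z=0$, such that no solution has a bounded $Z$.
\end{enumerate}
\end{theo}

Thus $\B_2$ and $\B_1$ are the exact radii of uniqueness in Theorems \ref{th1} and \ref{th2}. By (iii), \cite[Theorem 2.1]{HR} is false if smallness is just deleted, even for $L_y=0$. Two questions remain for generators without structure. We do not know whether $\B_2$ is also the exact threshold for the boundedness of $Z$. Nor do we know whether \hyp{BMO$^*$} alone gives some solution.

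\subsection{Applications to systems with special structures}\label{special}

\subsubsection{Non-Markovian Bensoussan--Frehse systems}

The next condition is a version of the a priori boundedness conditions of \cite{XZ}.
\begin{itemize}
\item[\hyp{AB}] There are vectors $a_1,\dots,a_m$ that positively span $\R^d$ such that, for all $l$,
\[a_l\cdot f(t,y,z)\le C\big(1+|y|+|z^\top a_l|(1+|z|)\big).\]
\end{itemize}

\begin{theo}\label{th4}
Let $\xi$ be bounded. Let $f$ be continuous in $(y,z)$ and satisfy \hyp{BF}, \hyp{AB} and $|f(t,y,0)|\le C(1+|y|)$. Then \eqref{bsde} has a solution with $Y$ bounded and $\bmo Z<\infty$. If \hyp H and \hyp D also hold, it is the only solution with $Y$ bounded, and $Z$ is bounded.
\end{theo}

There is no restriction on $d$, $k$, $T$ or the size of the data. For example, the theorem covers every system $f^i=z^i\cdot\ell^i(t,y,z)$ with $\ell^i$ continuous and $|\ell^i|\le C(1+|z|)$; take the vectors $\pm e_i$ in \hyp{AB}. It therefore contains the existence theorem of \cite{Wang}. The examples of \cite{Wang} show that uniqueness can fail without \hyp D.

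\subsubsection{Continuous generators of linear growth}

\begin{theo}\label{th5}
Let $\xi\in L^2$. Let $f$ be continuous in $(y,z)$ with $|f(t,y,z)|\le\alpha_t+C(|y|+|z|)$, where $\alpha\in L^2(dt\otimes d\PP)$. Then \eqref{bsde} has a solution, for all $d$ and $k$.
\end{theo}

\section{Generalities about BMO estimates and approximations}\label{tools}

\subsection{The linear estimate}

\begin{lem}\label{linear}
Let $\gamma\ge0$ satisfy $\bmo\gamma\le K<\B_1$. Let $U$ be a bounded It\^o process on $[t_1,t_2]$, with $dU=-F\,dt+V\,dW$ and
\[|F|\le(K_y+L_y\gamma^2)|U|+(K_z+2L_z\gamma)|V|+g.\]
Then $\|U\|_{\mathcal S^\infty}\le C\big(\|U_{t_2}\|_\infty+\bmo{\sqrt g}^2\big)$, where $C$ depends only on $K$, $T$ and the constants of \hyp H.
\end{lem}

\begin{proof}
Put $c=2L_z^2$ and $\mu=1/w-L_y$. By \eqref{constants}, the solution of $w'=1+c/\mu$, $w(0)=0$, reaches the value where $\mu=c$ exactly at $\B_1^2$. So for small $\eta>0$, the solution of
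\[w'=1+\eta+c/\mu,\qquad w(0)=\eta,\]
satisfies $\mu>c$ on $[0,K^2]$. Fix $p>2$ large and $\eta'>0$ such that, on $[0,K^2]$,
\begin{equation}\label{slack}
\min\Big(1,\frac{pw'}{p+w'}-1\Big)\ge\frac c\mu+\eta'.
\end{equation}

Let $x_t=\E_t\int_t^T\gamma^2\in[0,K^2]$, and write $dx=-\gamma^2dt+w(x)\,\sigma\cdot dW$. Take $\phi$ with $\phi'=-1/w$, and set $\Psi_t=e^{\lambda t+p\phi(x_t)}|U_t|^p$. The drift of $\Psi$ vanishes where $U=0$. Elsewhere put $u=U/|U|$, $v=V/|U|$, $v_r=v^\top u$ and $|v_\perp|^2=|v|^2-|v_r|^2$. By It\^o's formula the drift is $p\Psi$ times
\[\frac\lambda p-\frac{u\cdot F}{|U|}+\frac{|v_\perp|^2-|v_r|^2}2+\frac{\gamma^2}w+\frac{w'}2|\sigma|^2+\frac p2|v_r-\sigma|^2 .\]
The last two terms add up to at least $\frac12\frac{pw'}{p+w'}|v_r|^2$. Also $\mu\gamma^2-2L_z\gamma|v|\ge-\frac c{2\mu}|v|^2$. By \eqref{slack}, the displayed expression is at least
\[\lambda/p-K_y-K_z|v|+\tfrac{\eta'}2|v|^2-g/|U|,\]
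which is at least $-g/|U|$ for $\lambda$ large. Since $\Psi$ is bounded, localization gives
\[|U_t|^p\le C\,\E_t\Big[|U_{t_2}|^p+\int_t^{t_2}|U|^{p-1}g\Big].\]
Take the supremum and apply Young's inequality.
\end{proof}

We apply this lemma to differences of solutions, with $\gamma^2=(|Z|^2+|Z'|^2)/2$. The bound on $F$ follows from \hyp H by changing $y$ at whichever of $Z,Z'$ has the smaller norm. If the terminal difference is bounded, then $U$ is bounded by \eqref{gron} and \eqref{growth}.

\subsection{A Liouville property}

Fix $L,K>0$. An It\^o process $dU=-F\,dt+V\,dW$ on a stochastic interval $[\tau,T]$ is \emph{admissible} if $\bmo V\le K$ and one of the following holds:
\begin{enumerate}
\item[(a)] $|F|\le L|V|^2$, where $2L^2K^2<1+s_*$;
\item[(b)] $|F^i|\le L|V|\sum_{j\le i}|V^j|$ for all $i$.
\end{enumerate}
Admissibility is preserved by stopping, by adding an $\F_\tau$-measurable vector, and by multiplying by the indicator of an event of $\F_\tau$.

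\begin{lem}\label{liou}
For each $\e>0$ there is $\delta>0$, depending only on $\e,L,K,d$, such that every admissible $U$ satisfies
\[|U_\tau|+\E_\tau\int_\tau^T|V|^2\le\e\qquad\text{on }\{\E_\tau[|U_T|\wedge1]\le\delta\}.\]
\end{lem}

\begin{proof}
We may assume that this event is $\Omega$ and that $\delta\le1/2$. By the energy and BDG inequalities, all conditional moments of $\int_\tau^T|V|^2$ and of $\sup_t|U_t-U_\tau|$ are bounded by constants. Since $\PP_\tau(|U_T|<1)\ge1/2$, $U_\tau$ is bounded by a constant. So $U^*=\sup_t|U_t|$ also has bounded conditional moments.

Call $X$ \emph{small} if $\E_\tau[|X|\wedge1]$ is bounded by a deterministic quantity tending to $0$ with $\delta$. For the variables above, smallness implies that every conditional moment tends to $0$ uniformly.

\emph{Case (b).} We argue by induction on $i$, assuming that $\int|V^j|^2$ is small for $j<i$. Write $F^i=V^i\cdot\ell+G$, with $|\ell|\le L|V|$ and $|G|\le L|V|\sum_{j<i}|V^j|$. By Cauchy--Schwarz, $\int|G|$ is small, with bounded moments. Let $Q$ have density $\mathcal E=\mathcal E(\int_\tau^\cdot\ell\,dW)_T$. Then $X=U^i+\int_\tau^\cdot G$ is a square integrable $Q$-martingale, so
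\[|U^i_\tau|^2+\E^Q_\tau\int_\tau^T|V^i|^2=\E_\tau^Q|X_T|^2.\]
The right side tends to $0$ uniformly, by H\"older's inequality and the reverse H\"older inequality. Moreover $\PP_\tau(A)\le\PP_\tau(\mathcal E<\eta)+Q_\tau(A)/\eta$ and $\E_\tau|\log\mathcal E|\le C$. Hence $\int|V^i|^2$ is small.

\emph{Case (a).} Let $R(\delta)$ be the supremum of $\|U_\tau\|_\infty$ over all $\tau$ and all $U$ of type (a) with $\E_\tau|U_T|\le\delta$. Then $R(\delta)\le\delta+LK^2$. By localization and continuity, $|U_t|\le R(\delta)$ whenever $\E_t|U_T|<\delta$. We claim that $R:=R(0+)$ is zero.

Suppose $R>0$. Take $R'>\max(R,1/(2L))$, and $\delta_0$ with $R(\delta_0)<R'$. Define
\begin{equation}\label{bell}
h(r)=\frac rL+\frac{c}{2L^2}\big(e^{2Lr}-1\big),\qquad c=\frac{e^{-2LR'}}{2LR'-1}.
\end{equation}
On $(0,R']$ this function satisfies
\[h'>0,\qquad \tfrac12h''-Lh'+1=0,\qquad h'(r)\Big(L-\frac1{2r}\Big)\le1 .\]
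The last inequality reads $ce^{2Lr}(2Lr-1)\le1$.

Let $\E_\tau|U_T|\le\delta<\delta_0$. Let $\sigma\le T$ be the first time at which $U_t=0$ or $\E_t|U_T|\ge\delta_0$. On $[\tau,\sigma)$ we have $0<|U|\le R'$. Put $V_r=V^\top U/|U|$ and $|V_\perp|^2=|V|^2-|V_r|^2$. The drift of $h(|U|)+\int|V|^2$ is at least
\[|V_r|^2\Big(\tfrac12h''-Lh'+1\Big)+|V_\perp|^2\Big(1-h'\Big(L-\frac1{2|U|}\Big)\Big)\ge0 .\]
Therefore $h(|U_\tau|)\le K^2+\E_\tau h(|U_\sigma|)$. Doob's inequality gives $\E_\tau|U_\sigma|\le(R'/\delta_0+1)\delta$. Letting $\delta\to0$ we get $h(R)\le K^2$.

Now let $R'$ decrease to $\max(R,1/(2L))$, and put $s=2LR$. If $s\le1$, then $h(R)\to\infty$. If $s>1$, then
\[2L^2h(R)\to s+\frac{1-e^{-s}}{s-1}\ge1+s_*.\]
Both cases contradict (a), so $R=0$.

By Doob's inequality $\sup_t\E_t|U_T|$ is small, and hence so is $U^*$. We conclude with
\[\E_\tau\int_\tau^T|V|^2\le\E_\tau|U_T|^2+2L\,\E_\tau\Big[U^*\int_\tau^T|V|^2\Big].\qedhere\]
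\end{proof}

\subsection{A selection principle}

Let $\Q_m=\{jT2^{-m}:0\le j\le2^m\}$ and $\Q=\bigcup_m\Q_m$.

\begin{prop}\label{select}
For each level $N$, let $X^N$ be an adapted process in the unit ball of $\R^d$. Assume that if $A\in\F_s$ and $N=N'$ on $A\times(s,T]$, then $X^N_t=X^{N'}_t$ a.s.\ on $A$ for every $t\ge s$. Then there are levels $N^n\ge n$ such that $(X_q^{N^n})_n$ converges in $L^2$ for every $q\in\Q$.
\end{prop}

\begin{proof}
Fix an orthonormal basis $(\phi_i)_{i\ge1}$ of $L^2(\F_T)$ made of bounded variables, with $\phi_1=1$. For $s\in\Q$, define $\Sigma_s(N)=(\sigma_{i,q})_{i\ge0,\ q\in\Q\cap[s,T]}$ by
\[\sigma_{0,q}=\E_s|X_q^N|^2,\qquad\sigma_{i,q}=\E_s[\phi_iX^N_q]\quad(i\ge1).\]
This is an $\F_s$-measurable random element of a fixed countable product of closed balls, which is compact and metrizable. Let $\mathcal X_s$ be the Polish space of all such random elements, with convergence in probability.

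A subset of $\mathcal X_s$ is \emph{decomposable} if, with $\sigma$ and $\tilde\sigma$, it contains $\mathbf 1_A\sigma+\mathbf 1_{A^c}\tilde\sigma$ for all $A\in\F_s$. For $r\le s$, we say that $\sigma'\in\mathcal X_r$ \emph{extends} $\sigma\in\mathcal X_s$ if $\sigma'_{i,q}=\E_r\sigma_{i,q}$ for all $i$ and all $q\ge s$. This relation is transitive, and $\Sigma_r(N)$ extends $\Sigma_s(N)$.

\smallskip\noindent\textbf{Step 1 -- Random subsequences.}
Let $D_1\supset D_2\supset\cdots$ be closed decomposable subsets of $\mathcal X_r$. Suppose that $\sigma_n\to\sigma$ in $\mathcal X_s$ and that $\sigma'_n\in D_n$ extends $\sigma_n$. We claim that some $\sigma'\in\bigcap_nD_n$ extends $\sigma$.

After passing to a subsequence, $\E_r\sigma_n\to\E_r\sigma$ a.s. By compactness we can choose an $\F_r$-measurable cluster point $\sigma'(\omega)$ of $(\sigma'_n(\omega))_n$. It extends $\sigma$. Let $n_j(\omega)$ be the first index $n\ge j$ for which $\sigma'_n(\omega)$ is within $1/j$ of $\sigma'(\omega)$. Then $\sigma'_{n_j}\in D_j$, because $D_j$ is closed and decomposable. Since $\sigma'_{n_j}\to\sigma'$, the claim follows.

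\smallskip\noindent\textbf{Step 2 -- Limits and their defects.}
Let
\[D_s^0=\bigcap_n\overline{\{\Sigma_s(N):N\ge n\}}.\]
Two levels can be pasted on $(s,T]$ along an event of $\F_s$. So by the hypothesis, each set in this intersection is decomposable. The hypothesis also shows that $D_T^0$ is a single point. By Step 1, every element of $D^0_s$ has an extension in $D_r^0$, for $r\le s$.

For $\sigma\in D^0_s$ and $q\ge s$, define the defect
\[\Delta_q(\sigma)=\E\sigma_{0,q}-\sum_{i\ge1}|\E\sigma_{i,q}|^2 .\]
If $\Sigma_s(N^n)\to\sigma$, then $X_q^{N^n}$ converges weakly in $L^2$ to $\bar X_q=\sum_i\phi_i\,\E\sigma_{i,q}$, and
\begin{equation}\label{defect}
\Delta_q(\sigma)=\lim_n\E|X_q^{N^n}-\bar X_q|^2 .
\end{equation}
The defect has four properties.
\begin{itemize}
\item It is nonnegative. It is upper semicontinuous, being an infimum of continuous functions.
\item It is unchanged by extension.
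\item The set $\{\sigma\in D_s^0:\Delta_q(\sigma)=0\}$ is decomposable. Indeed, pasting two strongly convergent sequences gives a strongly convergent sequence, and \eqref{defect} applies.
\item $\Delta_s=0$ on $D^0_s$, because $X_s^{N^n}$ is the coordinate $(1,s)$ of $\Sigma_s(N^n)$.
\end{itemize}

\smallskip\noindent\textbf{Step 3 -- A minimal family.}
Call a family $(D_s)_{s\in\Q}$ \emph{stable} if each $D_s$ is a closed decomposable subset of $D_s^0$, if $D_T=D_T^0$, and if every element of $D_s$ has an extension in $D_r$ for each $r\le s$. All members of a stable family are nonempty, and $(D^0_s)$ is stable.

By Step 1 with $\sigma_n=\sigma$, the intersection of a decreasing sequence of stable families is stable. The disjoint union of the spaces $\mathcal X_s$ is separable and metrizable. So by the Lindel\"of property, the intersection of any chain of stable families is that of a countable subchain. Zorn's lemma now gives a minimal stable family $(D_s)$.

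\smallskip\noindent\textbf{Step 4 -- Zero defects are dense.}
Put
\[D_s^{(m)}=\{\sigma\in D_s:\ \Delta_q(\sigma)=0\text{ for all }q\in\Q_m\cap[s,T]\},\qquad D'_s=\bigcap_m\overline{D_s^{(m)}}.\]
These sets are decomposable, and $D'_T=D_T$. We show that $(D'_s)$ is stable.

Let $\sigma\in D'_s$ and $r<s$. Choose $\sigma_m\in D_s^{(m)}$ with $\sigma_m\to\sigma$. Within the family $(D_s)$, extend $\sigma_m$ successively to the points of $\Q_m\cap(r,s)$, in decreasing order, and then to $r$. On reaching a point $q$ we have $\Delta_q=0$, and later extensions preserve this. So $\sigma_m$ has an extension in $D_r^{(m)}$. By Step 1, $\sigma$ has an extension in $D'_r$.

Minimality gives $D'_0=D_0$. Thus for each $q\in\Q$ the set $\{\Delta_q=0\}$ is dense in $D_0$. It is a $G_\delta$ by upper semicontinuity. By Baire's theorem, some $\sigma\in D_0$ has all its defects equal to zero. Since $\sigma\in D_0^0$, there are levels $N^n\ge n$ with $\Sigma_0(N^n)\to\sigma$. Then \eqref{defect} completes the proof.
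\end{proof}

\section{Existence and uniqueness for general quadratic systems}\label{general}

\subsection{Proof of Theorem \ref{th1}}

Put $\e_0=\B_1/2$. Only integers $M$ for which \hyp{BMO} holds are considered, and no constant depends on $M$. By \hyp D, $\xi$ is Lipschitz and $|\theta_hf-f|\le C(1+|z|^2)\|h\|_{L^1}$. By continuity of $f$, the latter bound holds for all $(y,z)$ at once, for a.e.\ $(t,\omega)$.

\paragraph{Step 1 -- Propagation of regularity.}
Suppose that $Y_v^M$ is $\Lambda$-Lipschitz and that $Z^M$ has BMO norm at most $\e_0$ on $[u,v]$. We claim that $Y^M_t$ is $C(1+\Lambda)$-Lipschitz for all $t\in[u,v]$.

It suffices to consider $h$ supported in $[0,t]$. Such a shift leaves the increments of $W$ after $t$ unchanged, and it commutes with $\E_s$ for $s\ge t$. So $\theta_h(Y^M,Z^M)$ solves on $[t,v]$ the equation with shifted data. It has the same BMO norm there, and it is square integrable given $\F_t$. Apply Lemma \ref{linear} to $\theta_hY^M-Y^M$, with $g=C(1+|Z^M|^2)\|h\|_{L^1}$. This proves the claim.

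\paragraph{Step 2 -- Removal of the lower order terms.}
Let $(\bar Y,\bar Z)$ be the solution with data $(\xi,f(t,y,0))$. The same shift argument, with \eqref{gron} in place of Lemma \ref{linear}, shows that the $\bar Y_t$ have a common Lipschitz constant. Hence $\bar Z$ is bounded, by Lemma \ref{lip}. By \eqref{gron} and \eqref{growth}, $|Y^M-\bar Y|\le C$. Set
\[X_t=Y^M_t+\int_0^tf(r,\bar Y_r,0)\,dr=Y_t^M-\bar Y_t+\bar Y_0+\int_0^t\bar Z\,dW .\]
If $Y^M_t$ is Lipschitz, we apply Lemma \ref{lip} to the martingale $\E_\cdot[Y^M_t-\bar Y_t]$. This gives a constant $\Lambda(t)$, depending on $M$ only through the Lipschitz constant, such that
\begin{equation}\label{osc}
\E_s\big|\E_{s'}X_t-\E_sX_t\big|\le\Lambda(t)\sqrt{s'-s},\qquad s\le s'\le t .
\end{equation}

By \hyp{BF} or \eqref{growth}, we can write $dX=-(F+G)\,dt+Z^MdW$, where $(F,Z^M)$ satisfies (b) or (a), and $|G|\le\e|Z^M|^2+C_\e$ for every $\e>0$. Consequently $\E_s\int_s^t|G|\le\varpi(t-s)$, for a nondecreasing deterministic $\varpi$ with $\varpi(0+)=0$.

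Apply Lemma \ref{liou} to $X-c+\int_s^\cdot G$, stopped at $t$. We obtain $\delta_0>0$ such that, for $t-s\le\delta_0$ and every $\F_s$-measurable $c$,
\begin{equation}\label{epsreg}
\E_s\int_s^t|Z^M|^2\le\e_0^2\qquad\text{on }\{\E_s|X_t-c|\le\delta_0\}.
\end{equation}

\paragraph{Step 3 -- The pigeonhole argument.}
Let $\mathcal T$ be the set of times $t$ such that the variables $Y^M_r$, for all $r\ge t$ and all $M$, have a common Lipschitz constant. It is an interval containing $T$. Let $t^*=\inf\mathcal T$.

Fix a large integer $J$ and a small $\eta>0$. Choose successively $t_0\ge t_1\ge\dots\ge t_J$ in $\mathcal T\cap[t^*,t^*+\eta]$ with $\Lambda(t_j)^2(t_{j+1}-t^*)<\eta^2$. If $t^*=0$, put $u=0$. Otherwise choose $u\in[0,t^*)$, with $t^*-u\le\eta$, so that $\Lambda(t_j)^2(t_{j+1}-u)\le\eta^2$ for all $j<J$.

Let $s\in[u,t_J]$ and $e_j=\E_s\int_{t_{j+1}}^{t_j}|Z^M|^2$. Since $\sum_je_j\le\K^2$, the events $\{e_j\le\K^2/J\}$ cover $\Omega$. We have
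\[X_{t_{j+1}}=\E_{t_{j+1}}X_{t_j}+\E_{t_{j+1}}\int_{t_{j+1}}^{t_j}(F+G).\]
So on the $j$th event, \eqref{osc} gives
\[\E_s\big|X_{t_{j+1}}-\E_sX_{t_j}\big|\le\eta+C\K^2/J+\varpi(\eta).\]
We choose $J$ and $\eta$ so that this bound and $2\eta$ are both at most $\delta_0$. Then \eqref{epsreg} gives $\E_s\int_s^{t_{j+1}}|Z^M|^2\le\e_0^2$ on that event. As $t_J\le t_{j+1}$, the BMO norm of $Z^M$ on $[u,t_J]$ is at most $\e_0$.

By Step 1, $u\in\mathcal T$. This forces $t^*=0\in\mathcal T$. By Lemma \ref{lip}, the $Z^M$ are bounded uniformly in $M$. For large $M$ the truncation is therefore inactive, and $(Y,Z)=(Y^M,Z^M)$ solves \eqref{bsde}.

\paragraph{Step 4 -- Uniqueness.}
Let $(Y',Z')$ be as in the statement. Define $X'$ from $Y'$ as in Step 2. Then \eqref{epsreg} holds for $(X',Z')$, with another $\delta_0$. Let $v$ be the smallest time such that $Y'=Y$ on $[v,T]$, and suppose $v>0$. Since $X'_v=X_v$, \eqref{osc} and \eqref{epsreg} show that $Z'$ and $Z$ have BMO norm at most $\e_0$ on some interval $[u,v]$ with $u<v$. Lemma \ref{linear} gives $Y'=Y$ on $[u,v]$, a contradiction. \qed

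\subsection{Proof of Theorem \ref{th2}}

Part (ii) is Lemma \ref{linear} with $g=0$. Part (i) is the next proposition, applied to the truncations. In its statement, $(Y^N,Z^N)$ is defined from the given sequence $(f^n)$.

\begin{prop}\label{exist}
Let $\xi\in L^2$. Let $f^n$ be Lipschitz generators that converge to $f$ locally uniformly in $(y,z)$, for a.e.\ $(t,\omega)$. Assume $\bmo{Z^N}\le K$ for all levels $N\ge n_0$. Put $H=\alpha_t+C|y|+\kappa(|z|)$, with $\alpha\in L^2(dt\otimes d\PP)$ and $\kappa$ as in \hyp{BF}. Assume that one of the following holds for all $n$:
\begin{enumerate}
\item[(a)] $|f^n|\le L|z|^2+H$, where $2L^2K^2<1+s_*$;
\item[(b)] $|(f^n)^i|\le L|z|\sum_{j\le i}|z^j|+H$ for all $i$.
\end{enumerate}
Then \eqref{bsde} has a solution with $\bmo Z\le K$.
\end{prop}

\begin{proof}
\textbf{Step 1 -- Convergence at dyadic times.}
By \eqref{gron} and Doob's inequality, $\sup_t|Y_t^N|\le\Theta$ for a single $\Theta\in L^2$ and all $N\ge n_0$. By uniqueness for Lipschitz equations, $X^N=Y^N/(1+|Y^N|)$ satisfies the hypothesis of Proposition \ref{select}. We obtain levels $N^n\ge n$ whose solutions $(Y^n,Z^n)$ satisfy $Y_q^n\to Y_q$ in $L^2$ for every $q\in\Q$.

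Write $dY^n=-(F^n+G^n)\,dt+Z^ndW$, where $(F^n,Z^n)$ is as in the definition of admissibility and $|G^n|\le C(\alpha+\Theta+\kappa(|Z^n|))$. The sequence $(G^n)$ is uniformly integrable on $[0,T]\times\Omega$.

Let $\sigma_j\le\sigma_j'$ be stopping times with $\sigma'_j-\sigma_j\to0$. Let $c_j$ be $\F_{\sigma_j}$-measurable, and let $(n_j)$ be any sequence of indices. Apply Lemma \ref{liou} to $Y^{n_j}-c_j+\int_{\sigma_j}^\cdot G^{n_j}$, stopped at $\sigma'_j$. With all limits taken in probability, we get
\begin{equation}\label{back}
Y^{n_j}_{\sigma'_j}-c_j\to0\quad\Longrightarrow\quad Y^{n_j}_{\sigma_j}-c_j\to0 .
\end{equation}
Suppose that $\sigma_j$ and $\sigma'_j$ take values in finite subsets of $\Q$. Taking $n_j$ large, we see that \eqref{back} then also holds with $Y$ in place of $Y^{n_j}$.

\smallskip\noindent\textbf{Step 2 -- The limit is continuous.}
For every partition $(q_i)$ in $\Q$,
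\[\sum_i\E\big|\E_{q_i}Y_{q_{i+1}}-Y_{q_i}\big|\le\sup_n\E\int_0^T|F^n+G^n|<\infty .\]
So $(Y_q)_{q\in\Q}$ is a quasimartingale. Almost surely it has left and right limits along $\Q$ at every point \cite[Chapter VI]{DM}. Let $\tilde Y$ be the process of right limits, with $\tilde Y_T=\xi$. It is adapted and c\`adl\`ag.

For a stopping time $\tau$, let $[\tau]_m$ be the first point of $\Q_m$ strictly after $\tau$, with $[T]_m=T$. Then $Y_{[\tau]_m}\to\tilde Y_\tau$. For $q\in\Q$, take $\sigma_j=q$, $\sigma'_j=[q]_j$ and $c_j=\tilde Y_q$ in \eqref{back}. This gives $Y_q=\tilde Y_q$, so we may write $Y$ for $\tilde Y$.

Let $\tau>0$ be a stopping time, announced by stopping times $\tau_j<\tau$. Put $\sigma_j=[\tau_j]_{m_j}$ and $\sigma'_j=[\tau]_{m_j}$, where $m_j\to\infty$ so fast that $\PP(\sigma_j<\tau)\to1$. Then $Y_{\sigma_j}\to Y_{\tau-}$ and $Y_{\sigma'_j}\to Y_\tau$ in probability. Since martingales are continuous, $c_j:=\E_{\sigma_j}Y_\tau\to Y_\tau$. Now \eqref{back} gives $Y_{\tau-}=Y_\tau$. Hence $Y$ is continuous.

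\smallskip\noindent\textbf{Step 3 -- Uniform convergence.}
Let $m_n\to\infty$ so slowly that $\max_{q\in\Q_{m_n}}|Y_q^n-Y_q|\to0$ in probability. Fix $\e>0$, and set
\[\sigma_n=\inf\{t:|Y^n_t-Y_t|\ge\e\}\wedge T,\qquad\sigma'_n=[\sigma_n]_{m_n},\qquad c_n=Y_{\sigma_n}.\]
Since $Y$ is continuous, $Y^n_{\sigma'_n}-c_n\to0$ in probability. By \eqref{back}, $Y^n_{\sigma_n}-Y_{\sigma_n}\to0$ in probability. Thus $\PP(\sup_t|Y^n_t-Y_t|\ge\e)\to0$. By domination, $Y^n\to Y$ in $\mathcal S^2$.

\smallskip\noindent\textbf{Step 4 -- Passage to the limit.}
By the energy inequality, the variables $\int_0^T|F^n+G^n|$ are bounded in $L^2$. It\^o's formula for $|Y^n-Y^m|^2$ then gives
\[\E\int_0^T|Z^n-Z^m|^2\le C\|Y^n-Y^m\|_{\mathcal S^2}.\]
So $Z^n\to Z$ in $\mathcal H^2$, and $\bmo Z\le K$ by Fatou's lemma. The drifts $f^{N^n_t}(t,Y^n_t,Z^n_t)$ converge in measure to $f(t,Y_t,Z_t)$. They are uniformly integrable, being bounded by $C(1+\alpha+\Theta+|Z^n|^2)$. Hence $(Y,Z)$ solves \eqref{bsde}.
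\end{proof}

\subsection{Proof of Theorem \ref{th3}}

We identify $\R^2$ with $\CC$. In (i) and (ii) the generators do not depend on $t$ and are homogeneous of degree two in $z$. It is therefore enough to construct solutions on $[0,\infty)$, driven by a Brownian motion $B$, that are constant after a finite stopping time $\zeta$. To return to $[0,T]$, take a smooth increasing bijection $A:[0,T)\to[0,\infty)$ with $A'>0$, and set $B_{A(t)}=\int_0^t\sqrt{A'}\,dW$. This preserves the equation and the BMO norm.

\paragraph{Proof of (i).}
Put $L=L_z$ and $\chi(r)=\min(1,r/\e)$. Take $\xi=0$ and
\[f(y,z)=L|z|^2\,y/\max(|y|,\e).\]
Then \hyp H holds with $L_y=L/\e$, \hyp D holds, and $(0,0)$ solves \eqref{bsde} and all its truncations.

Let $R=s_*/(2L)$, and let $h$ be the function \eqref{bell} with $R'=R$. Then $h(R)=\B_2^2$ and $h'(R)(L-\frac1{2R})=1$. Let $H$ solve
\[\tfrac12H''-L\chi H'+1=0,\qquad H(0)=0,\qquad H'(R)=(1+\eta)h'(R).\]
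As $\eta,\e\to0$, $H\to h$ in $C^1[0,R]$. Choose $\eta$ small, and then $\e<R/2$ small, so that
\[H(R)\le K^2,\qquad H'>0,\qquad H'(r)\Big(L-\frac1{2r}\Big)\ge1\ \text{ on }[R-\e,R].\]

Define $Y=re^{i\theta}$, starting from $r=R-\e$, $\theta=0$, by alternating two phases.
\begin{enumerate}
\item $dr=-L\chi(r)\,dt+dB$ and $d\theta=0$, until $r$ reaches $0$ or $R$. At $0$ the process stops; this time is $\zeta$.
\item From $r=R$: $dr=(\frac1{2r}-L)\,dt$ and $d\theta=dB/r$, until $r=R-\e$.
\end{enumerate}
The second phase has a fixed positive length, so the switches do not accumulate. By It\^o's formula, $dY=-f(Y,Z)\,dt+Z\,dB$, with $Z=e^{i\theta}$ in the first phase and $Z=ie^{i\theta}$ in the second. Up to time $\zeta$, $H(r_t)+t$ is a nonnegative supermartingale. So $\E_\tau(\zeta-\tau)^+\le H(R)\le K^2$. Thus $(Y,Z)$ is a nonzero solution with $\bmo Z\le K$.

\paragraph{Proof of (ii).}
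Put $a=L_y$, $b=2(L_z-a\e)$ and $c=b^2/2$. On $\CC^2$ take
\[f_1=0,\qquad f_2(y,z)=b\,z_1z_2+a|z_1|^2\rho^\e(y_2).\]
We have $|z_1z_2-z_1'z_2'|\le\frac12|z+z'|\,|z-z'|$. So \hyp H holds with the given $L_y,L_z$, and \hyp{BF} holds as well.

Let $w$ solve $w'=1+c/\mu$, $w(0)=0$, where $\mu=1/w-a$. Let $x_0$ be the point where $\mu=c$. As $\e\to0$, $x_0\to\B_1^2$; fix $\e$ so that $x_0<K^2$. Take $x_1\in(x_0,K^2)$ so close to $x_0$ that $0<\mu\le c$ on $[x_0,x_1]$. Let $\Phi$ solve $\Phi'=\Phi/w$ with $\Phi(x)\sim x$ at $0$. Then $\Phi/w$ is bounded on $(0,x_1]$.

Starting from $x=x_0$, $\theta=0$, alternate two phases.
\begin{enumerate}
\item $dx=-dt+\frac2b(1-aw(x))\,dB$ and $d\theta=0$, until $x$ reaches $0$ or $x_1$. At $0$ the process stops; this time is $\zeta$. In this phase put $n=1$.
\item From $x=x_1$: $dx=-dt$ and $d\theta=v\,dB$, with $v=b+\sqrt{b^2-2\mu}$, until $x=x_0$. In this phase put $n=-i$.
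\end{enumerate}
Up to time $\zeta$, $x_t+t$ is a nonnegative local martingale. So $\E_\tau(\zeta-\tau)^+\le x_1$.

Let $U=\Phi(x)e^{i\theta}$. In the first phase, It\^o's formula and $\Phi''/\Phi=(1-w')/w^2$ give the integrand $V=2\mu U/b$ and the drift $-(2\mu+a)U$. In the second phase, $V=ivU$ and the drift is $-(\mu+a+v^2/2)U=-(a+bv)U$. So in both phases
\[dU=-(b\,nV+aU)\,dt+V\,dB .\]
Moreover $U$ and $V$ are bounded, and $U_\zeta=0$.

Put $Y_1=\int_0^{\cdot\wedge\zeta}n\,dB$ and $\xi=(Y_1(\zeta),0)$. For all small $\delta\ge0$, the pair $(Y_1,\delta U)$ is a solution with $\bmo Z^2\le x_1(1+C\delta^2)\le K^2$. For $\delta=0$ it also solves every truncated equation, which gives \hyp{BMO$^*$}.

\paragraph{Proof of (iii).}
The generator below squares the solution once on each dyadic time interval, and this amplifies its dependence on the earlier noise. We take $T=1$.

\emph{The profile.} Let $B$ be a Brownian motion, and let $p_t$ be the density of $B_t$. Put $\vartheta(x)=\max(-c,\min(c,x/\e))$ and $g=e^{i\vartheta}$. For small $\e$, choose $c=c(\e)\in(0,\pi)$ such that $\E g(B_2)=0$; then $c\to\pi/2$ as $\e\to0$. Let $G(t,x)=\partial_x\E g(x+B_{2-t})$. As $\e\to0$, $G(t,x)\to2i\,p_{2-t}(x)$ uniformly on $[0,1]\times\R$.

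Fix $\e$ so that $|\mathrm{Re}\,G|\le1/10$ on this set and $|G(0,0)|>1/4$. Then $\mathrm{Re}(-G^2)>0$ wherever $|G|\ge1/4$. Also $G^2(t,-x)$ is the conjugate of $G^2(t,x)$. Put $\chi(r)=\min(1,(r-\frac14)^+)$. For $a\in[0,1]$ define, with $G=G(t,B_t)$,
\[\Gamma(a)=a^2\,\E\int_0^1\mathrm{Re}(-G^2)\,\chi(a|G|)\,dt .\]
The function $\Gamma$ is continuous and nondecreasing, $\Gamma(1)>0$, and $\Gamma(aa')\le a^2\Gamma(a')$.

\emph{The data.} Let $t_n=2^{-n}$ for $n\ge0$. Split $[t_{n+1},t_n]$ into three consecutive intervals $I_n^1,I_n^2,I_n^3$ of equal length $\delta_n$. Let $\Delta_n$ be the increment of $W$ over $I_n^1$. Let $(B^n_t)_{t\le2}$ be the Brownian motion obtained by rescaling the increments of $W$ on $I_n^2\cup I_n^3$. Set
\[S_n=\sum_{j\ge n}\Delta_j^-,\qquad\Psi_n=\sum_{j\ge n}2^{n-j}\vartheta(B^j_2),\qquad\xi=(e^{-S_0+i\Psi_0},0)\in\CC^2 .\]
Since $2^{-j}\delta_j^{-1/2}$ is bounded, $\xi$ has a bounded Malliavin derivative.

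Define functions $a_n$ on $[0,\infty)$ by
\begin{equation}\label{rec}
a_0(s)=e^{-s},\qquad a_{n+1}(s)=b_n\,\E\,\Gamma\big(a_n(s+\Delta_n^-)\big),
\end{equation}
where $b_n$ is chosen so that $a_{n+1}(0)=1$. Since $\PP(\Delta_n^-=0)=1/2$, we have $b_n\le2/\Gamma(1)$. By induction, $a_n$ is continuous and $a_n(s+s')\le e^{-2^ns}a_n(s')$.

Index the two complex coordinates by $0$ and $1$. On $[t_{n+1},t_n]$, call coordinate $n\bmod2$ the input and the other one the output. On $I_n^2$ put
\[f_{\rm in}=0,\qquad f_{\rm out}(t,z)=-b_n\,z_{\rm in}^2\,\chi\big(\sqrt{\delta_n}\,|z_{\rm in}|\big).\]
Put $f=0$ at all other times. Since $|\nabla_zf|\le C|z|$, \hyp H holds with $K_y=L_y=K_z=0$.

\emph{The truncated solutions.} We show by induction that $Y^M_{t_n}$ has output $0$ and input $a_n^M(S_n)e^{i\Psi_n}$, for some function $a_n^M$ with $0\le a^M_n\le a_n$.

This input equals $A\,g(B_2^n)$, where $A=a_n^M(S_n)e^{i\Psi_{n+1}/2}$ is known at the left end of $I_n^2$. On $I_n^2\cup I_n^3$ the input is therefore a martingale started from $0$, and on $I_n^2$ its integrand is $\delta_n^{-1/2}A\,G(t,B^n_t)$. Multiplying $A$ by $e^{i\psi}$ multiplies the output by $e^{2i\psi}$. So the output at the left end of $I_n^2$ is $b_ne^{i\Psi_{n+1}}\Gamma_n^M(|A|)$, where
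\[\Gamma_n^M(a)=-a^2\,\E\int_0^1\lambda_t^2\,G^2\,\chi(\lambda_ta|G|)\,dt ,\]
and $\lambda_t\in[0,1]$ is the factor by which the truncation multiplies $Z^M$.

For real $A$, the Lipschitz equation for the output is invariant under the change $B^n\to-B^n$ combined with conjugation. By uniqueness, $\Gamma_n^M(a)$ is real. Taking real parts then gives $0\le\Gamma_n^M\le\Gamma$. On $I_n^1$ the solution is a martingale. This completes the induction, with $a^M_{n+1}(s)=b_n\E\,\Gamma_n^M(a_n^M(s+\Delta_n^-))$.

\emph{The BMO bound.} On $[t_{n+1},t_n]$ the input is a martingale bounded by $e^{-2^nS_{n+1}}$, and the drift of the output is at most $b_n|Z^M_{\rm in}|^2$. Hence, for $t$ in this interval,
\[\E_t\int_t^{t_n}|Z^M|^2\le Ce^{-2^nS_{n+1}}.\]
For $j\le2n$ we have $2^n\sqrt{\delta_j}\ge6^{-1/2}$, so $\E e^{-2^n\Delta_j^-}\le q$ for an absolute constant $q<1$. Let $t\in[t_{l+1},t_l]$. The increments $\Delta_j$ with $j<l$ are independent of each other and of $\F_t$. Therefore
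\[\E_t\int_t^1|Z^M|^2\le C+C\sum_{n<l}q^{\min(n,\,l-n-1)}\le C',\]
uniformly in $l$ and $M$. This is \hyp{BMO}.

\emph{Blow-up.} For any solution of \eqref{bsde}, the same induction applies with $\lambda=1$ and gives \eqref{rec}. So $|Z|\ge\delta_n^{-1/2}a_n(S_n)|G(t,B_t^n)|$ on $I_n^2$. Since $a_n(0)=1$ and $0$ lies in the support of $S_n$, the essential supremum of $|Z|$ is at least $\frac14\delta_n^{-1/2}$ for every $n$. \qed

\section{Proofs of the results of Section \ref{special}}\label{appl}

Let $\pi_n$ be the projection of $\R^d$ on the centred ball of radius $n$. In this section, $f^n$ is the convolution in $(y,z)$ of $\pi_nf(t,y,\rho^nz)$ with a smooth probability kernel supported in the ball of radius $1/n$. These generators are bounded and Lipschitz, and they converge to $f$ locally uniformly in $(y,z)$.

\subsection{Proof of Theorem \ref{th4}}

We first give the a priori estimates. The nested exponentials in the proof are due to Bensoussan and Frehse \cite{BF}; see also \cite{XZ}.

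\begin{lem}\label{apriori}
Let a generator $g$ satisfy, for all $i$,
\begin{equation}\label{bfg}
|g^i(t,y,z)|\le C_0|z|\sum_{j\le i}|z^j|+C_0(1+|y|)+\kappa(|z|).
\end{equation}
Every solution with $|Y|\le R$ satisfies $\bmo Z\le K$, where $K$ depends only on $R,C_0,\kappa,d,T$. If $g$ also satisfies \hyp{AB}, then every bounded solution satisfies $|Y|\le R_0$, where $R_0$ depends only on $\|\xi\|_\infty$, $T$ and the data of \hyp{AB}.
\end{lem}

\begin{proof}
For a $C^2$ function $\Phi$, put
\[\mathcal L\Phi=\tfrac12\mathrm{tr}(z^\top\nabla^2\Phi\,z)-\nabla\Phi\cdot g-C_0|z|\,|z^\top\nabla\Phi| .\]
By downward induction on $i$ we construct $\Phi_i(y^i,\dots,y^d)\ge0$ such that, for $|y|\le R$,
\begin{equation}\label{lyap}
\mathcal L\Phi_i\ge\sum_{j\ge i}|z^j|^2-C_i\Big(1+\sum_{j<i}|z^j|^2\Big).
\end{equation}
Start from $\Phi_{d+1}=0$ and $C_{d+1}=0$. Set
\[\Phi_i=\exp\big(\lambda(y^i)^2+A\Phi_{i+1}\big),\qquad A=2C_0^2+2,\qquad\lambda=A(1+C_{i+1}).\]
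Put $w=Az^\top\nabla\Phi_{i+1}$ and $v=2\lambda y^iz^i+w$. By \eqref{bfg} and Young's inequality,
\[|2\lambda y^ig^i|\le C_0|z|(|v|+|w|)+|z|^2+C\Big(1+\sum_{j<i}|z^j|^2\Big).\]
Therefore
\[\frac{\mathcal L\Phi_i}{\Phi_i}\ge\lambda|z^i|^2+A\,\mathcal L\Phi_{i+1}+\tfrac12|v|^2-2C_0|z||v|-|z|^2-C\Big(1+\sum_{j<i}|z^j|^2\Big).\]
Use $\frac12|v|^2-2C_0|z||v|\ge-2C_0^2|z|^2$, the induction hypothesis, and $1\le\Phi_i\le C$. This gives \eqref{lyap}. For $i=1$, It\^o's formula and localization give $\bmo Z^2\le\sup_{|y|\le R}\Phi_1+C_1T$.

Now assume \hyp{AB}. Along a bounded solution, $a_l\cdot g\le C(1+|Y|)+(Z^\top a_l)\cdot\ell$, with $|\ell|\le C(1+|Z|)$. By the first part, $\ell$ is BMO. Girsanov's theorem gives
\[a_l\cdot Y_t\le|a_l|\,\|\xi\|_\infty+C\int_t^T(1+\|Y_s\|_\infty)\,ds .\]
Since the $a_l$ positively span $\R^d$, we have $|y|\le C\max_la_l\cdot y$. Gronwall's lemma concludes.
\end{proof}

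The maps $\pi_n$ and $\rho^n$ multiply their argument by a scalar in $[0,1]$. The convolution adds terms bounded by $C(1+|z|)$ to \eqref{bfg}, and replaces $\kappa$ by $\kappa(\cdot+1)$. In \hyp{AB} it only changes the constant, because it moves $z^\top a_l$ by at most $|a_l|/n$ while $|\rho^nz|\le n$. So the $f^n$ satisfy \eqref{bfg} and \hyp{AB} uniformly in $n$, and so do the generators $f^{N_t}$.

Each $Y^N$ is bounded, since $\xi$ and $f^{N_t}$ are bounded. Lemma \ref{apriori} then bounds $Y^N$ and $\bmo{Z^N}$ uniformly in $N$. Proposition \ref{exist}(b) gives a solution, and its $Y$ is bounded as a limit of the $Y^N$.

Assume also \hyp H and \hyp D. The truncations $f(t,y,\rho^Mz)$ satisfy \eqref{bfg} and \hyp{AB} uniformly, and their solutions are bounded by \eqref{gron}. So \hyp{BMO} holds. By Lemma \ref{apriori}, every solution with $Y$ bounded has $\bmo Z<\infty$. Theorem \ref{th1} gives the remaining assertions. \qed

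\subsection{Proof of Theorem \ref{th5}}

We have $|f^n|\le\alpha_t+C(2+|y|+|z|)$. The usual estimate, from It\^o's formula for $e^{\lambda t}|Y_t|^2$, gives for all levels
\[|Y_t^N|^2+\E_t\int_t^T|Z^N|^2\le C\,\E_t\Big[1+|\xi|^2+\int_0^T\alpha^2\Big].\]
So the variables $|Y^N_t|^2$ are uniformly integrable, and the drifts are bounded in $L^2(dt\otimes d\PP)$.

Apply Proposition \ref{select} to $Y^N/(1+|Y^N|)$. We obtain levels $N^n\ge n$ whose solutions $(Y^n,Z^n)$ have $Y^n_q$ convergent in $L^2$ for every $q\in\Q$. For $t\le q$ we have $\|Y_t^n-\E_tY^n_q\|_{L^2}\le C\sqrt{q-t}$. Hence $(Y^n_t)$ is Cauchy in $L^2$ for every $t$. By dominated convergence, $(Y^n)$ is Cauchy in $L^2(dt\otimes d\PP)$. It\^o's formula gives
\[\E\int_0^T|Z^n-Z^m|^2\le C\|Y^n-Y^m\|_{L^2(dt\otimes d\PP)},\]
so $(Z^n)$ converges in $\mathcal H^2$. Let $(Y,Z)$ be the limit. By continuity and linear growth, the drifts converge in $L^2(dt\otimes d\PP)$ to $f(t,Y_t,Z_t)$. Then $Y^n\to Y$ in $\mathcal S^2$, and $(Y,Z)$ solves \eqref{bsde}. \qed

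\section{Appendix -- Technical proof}

\begin{proof}[Proof of Lemma \ref{lip}]
Let $s\le u<v$, $A\in\F_s$, and let $e\in\R^k$ be a unit vector. Put $h=e\mathbf 1_{(u,v]}$ and $\Delta=e\cdot(W_v-W_u)$. The Cameron--Martin formula gives
\[\E\big[\mathbf 1_AY_v\,e^{\lambda\Delta-\lambda^2(v-u)/2}\big]=\E[\mathbf 1_A\,\theta_{\lambda h}Y_v].\]
Differentiating at $\lambda=0$, we get $|\E[\mathbf 1_AY_v\Delta]|\le\Lambda(v-u)\PP(A)$. On the other hand,
\[\E[\mathbf 1_AY_v\Delta]=\E\Big[\mathbf 1_A\int_u^vZe\,dr\Big]-\E\Big[\mathbf 1_A\Delta\int_u^vF\,dr\Big].\]
The last term has norm at most $(v-u)(\E\int_u^v|F|^2)^{1/2}$. Sum over a partition of $[s,t]$ and let its mesh tend to $0$. This gives
\[\Big|\E\Big[\mathbf 1_A\int_s^tZe\,dr\Big]\Big|\le\Lambda(t-s)\PP(A).\]
The sets $A\times(s,t]$ form a semiring that generates the predictable $\sigma$-field on $\Omega\times(0,T]$. Hence $|Ze|\le\Lambda$ a.e. Apply this to the $k$ basis vectors.
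\end{proof}

\end{document}
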